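\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Dehn Surgery and Exotic Einstein Metrics on Locally Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed locally symmetric space of non-compact type may carry Einstein metrics which are not locally symmetric. The examples are products of two hyperbolic 3-manifolds. A single such product may carry arbitrarily many of these metrics, all strictly stable.
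\end{abstract}

\maketitle

\section{Introduction.}

This paper concerns the uniqueness of Einstein metrics on closed locally symmetric spaces of non-compact type. We use the normalization
\begin{equation}\label{ein}
\Ric_g=-2g,
\end{equation}
which holds for hyperbolic 3-manifolds and their products.

In dimension 3, Mostow rigidity says that a closed manifold has at most one metric satisfying \eqref{ein}. In dimension 4, the locally symmetric metric is still the only Einstein metric on a real or complex hyperbolic manifold, by Besson--Courtois--Gallot \cite{BCG} and LeBrun \cite{Le}. One is led to ask whether Mostow rigidity always extends in this way: is every Einstein metric on a closed locally symmetric space of non-compact type itself locally symmetric? We show that the answer is no.

Call a metric satisfying \eqref{ein} {\it strictly stable} if the linearized Einstein operator $L$ of \S 2.1 is positive.

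\begin{theorem}\label{main}
There is a closed hyperbolic $3$-manifold $Y$ with the following property. Let $Z_0$ be a closed orientable hyperbolic $3$-manifold containing a closed, embedded, orientable, non-separating totally geodesic surface, and let $k\ge1$. Then $Z_0$ has a finite cover $Z$ such that $Y\times Z$, with its standard smooth structure, carries strictly stable metrics $g_1,\dots,g_k$ satisfying \eqref{ein} and
$$\vol(Y)\vol(Z)<\vol(g_1)<\dots<\vol(g_k).$$
None of these metrics is locally symmetric.
\end{theorem}

The last sentence follows from the volume inequality and Mostow rigidity. Manifolds $Z_0$ of the required kind are given in \cite{Mi}. Taking a product with a further hyperbolic manifold, suitably scaled, one obtains:

\begin{corollary}
For $n=6$ and every $n\ge 8$, some closed locally symmetric $n$-manifold of non-compact type admits an Einstein metric which is not locally symmetric.
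\end{corollary}

To our knowledge these are the first such examples. The manifolds $Y\times Z$ are rigid in the other usual senses. The product metric is isolated among Einstein metrics \cite{Ko}, and it is characterized by minimal entropy \cite{CF}.

Our starting point is Anderson's Dehn filling theorem for Einstein metrics \cite{An}, see also \cite{Ba}. That construction, and those of Fine--Premoselli \cite{FP} and Hamenst\"adt--J\"ackel \cite{HJ2} on the branched covers of \cite{GT}, produce new metrics by changing the manifold. Here we make two changes which cancel topologically but not metrically.

The main object is a {\it wall}. This is a complete Einstein warped product $X\times\Sigma$, where $\Sigma$ is a hyperbolic surface and $X$ is a cobordism from $Y$ to a hyperbolic manifold $Y^+$ of about twice the volume. The first change inserts into $Y$ the double of a manifold $A$ with geodesic boundary. It creates two conical singularities, of angles $3\pi$ and $\pi$. The second change is a Dehn surgery along a short geodesic of $A$, realized by a Taub--NUT bubble. It attaches a 2-handle which kills all the topology of $A$, so that $Y\to X$ is a homotopy equivalence. Thus $Y$ can be replaced by $Y^+$ over a region of $Z$ without changing the diffeomorphism type of the product.

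Unlike the models in \cite{An} and \cite{FP}, the metrics which resolve the two cones are not explicit. They solve a system of partial differential equations on a surface. We construct them by a continuity method, based on a sum of squares identity for $L$. Branched covers along such codimension 2 submanifolds of hyperbolic products have recently been studied from the viewpoint of non-positive curvature in \cite{CLMM}.

Background results are collected in \S 2, and the cones are resolved in \S 3. Theorem \ref{main} is proved in \S 4, and \S 5 contains some remarks. Two computations are placed in Appendix A.

\section{Background Material.}

{\bf \S 2.1.} Write $\delta^*\xi$ for the symmetrized covariant derivative, and set
$$Lh=\nabla^*\nabla h-2\mathring R(h),\qquad Q(h)=\la Lh,h\ra .$$
Unlabelled norms are $L^2$ norms, and TT means trace-free and divergence-free. If \eqref{ein} holds, then
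\begin{equation}\label{comm}
\tr L=(-\Delta+4)\tr,\qquad \dv L=(\nabla^*\nabla+2)\dv,\qquad L\delta^*=\delta^*(\nabla^*\nabla+2).
\end{equation}
Hence the spectrum of $L$ below 2 comes from TT tensors.

Given an approximate solution $\tilde g$, we use, as in \cite{An}, the operator
$$\Phi(g)=\Ric_g+2g-\delta_g^*\xi,\qquad \xi=\dv_{\tilde g}g-\tfrac12d\tr_{\tilde g}g .$$
Its derivative at $\tilde g$ is $\frac12L$, up to a term of order zero bounded by $C|\Ric_{\tilde g}+2\tilde g|$. If $\Phi(g)=0$, the Bianchi identity gives
\begin{equation}\label{gauge}
\nabla^*\nabla\xi+2\xi=(\Ric_g+2g)(\xi).
\end{equation}
So $\xi=0$ and $g$ is Einstein whenever the right side can be absorbed after pairing with $\xi$.

Fix a large Sobolev order $m$. In collapsed regions local estimates are applied on local covers, so the Sobolev constant of a unit ball $B$ is $C\vol(B)^{-1/2}$. The contraction principle then gives the following standard fact.

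\smallskip
\noindent (P) {\it Suppose $\tilde g$ has bounded curvature, with its derivatives, unit balls of volume at least $v\in(0,1]$, and $Q(h)\ge c\|h\|^2$. If $\kappa=\|\Ric_{\tilde g}+2\tilde g\|_{H^{m-2}}$ is a sufficiently small multiple of $\sqrt v$, then there is a solution $\tilde g+h$ of \eqref{ein} with $\|h\|_{H^m}\le C\kappa$. It has the symmetries of $\tilde g$.}
\smallskip

Lower bounds for $Q$ will be patched by the formula
\begin{equation}\label{ims}
Q(h)=\sum Q(\zeta_ih)-\sum\big\||\nabla\zeta_i|h\big\|^2,\qquad \sum\zeta_i^2=1 .
\end{equation}

On a hyperbolic 3-manifold, Koiso's formula \cite{Ko} gives $L\ge1$, and Bochner's formula gives $\nabla^*\nabla\ge2$ on 1-forms. On a product of two such manifolds, $L$ preserves the three blocks of a symmetric tensor. Together with Kato's inequality this gives, for $h$ of compact support,
\begin{equation}\label{gap}
Q(h)\ge\|h\|^2,\qquad\text{and}\qquad Q(h)\ge2\|h\|^2\ \text{ if $-\Delta\ge1$ on each factor.}
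\end{equation}
One has $-\Delta\ge1$ on a collar $dy^2+\cosh^2y\,g_S$, and on a tube about a closed geodesic. Indeed, apply $\int|\nabla f|^2\ge\int(\dv V-|V|^2)f^2$ with $V=\tanh y\,\partial_y$, or with $V$ the unit radial field. These inequalities hold pointwise up to divergences, so a local product structure suffices.

\medskip
{\bf \S 2.2.} Let $g=g_B+e^{2u}g_S$ satisfy \eqref{ein}, where $S$ is a closed oriented hyperbolic surface. The equation does not depend on the choice of $S$. Assume that $B$ is complete, of bounded geometry and infinite volume, and that $u$ is bounded below with bounded derivatives. A tensor is {\it $S$-invariant} if it has the form $H+\psi e^{2u}g_S$, with $H$ and $\psi$ defined on $B$.

The remaining tensors separate into three types preserved by $L$, cf.\ \cite{KIS}. The {\it scalar} type is built from a non-constant eigenfunction on $S$, the {\it vector} type from a coclosed eigenform, and the {\it tensor} type from a holomorphic quadratic differential. The next lemma is suggested by the link between dynamical and thermodynamical stability of black branes, cf.\ \cite{HW}.

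\begin{lemma}\label{fibre}
Suppose that for some $c>0$ and every $S$:

{\rm (a)} $Q(h)\ge c\|h\|^2$ on $S$-invariant tensors;

{\rm (b)} $Q(h)\ge c\|h\|^2$ on all tensors supported outside a fixed compact subset of $B$;

{\rm (c)} every $L^2$ solution of $Lh=0$ of scalar or vector type has $e^uh\in L^2$.

\noindent Then $L\ge c'>0$, with $c'$ independent of $S$. If $B$ itself has a warped surface fibre, the same holds within the class of tensors invariant along that fibre.
\end{lemma}

\begin{proof}
The scalar and vector types with eigenvalue $\mu>0$ give an operator $L_\mu$ on a fixed bundle over $B$. Only its terms of order zero depend on $\mu$. They extend continuously to $\mu=0$ and equal $\mu e^{-2u}+O(1+\sqrt\mu)$. The limit $L_0$ is the sum of the operator on invariant tensors and copies of the operator belonging to a harmonic 1-form. The tensor type gives one further operator, independent of $S$.

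By (b), the spectra below $c$ are discrete, and \eqref{ims} gives $L_\mu\ge c/2$ for large $\mu$. By continuity in $\mu$, it is enough to show that the vector and tensor types are positive and that the scalar type has no kernel. We may work on an actual surface, since every $\mu>0$ is an eigenvalue of one. (Eigenvalues are continuous on Teichm\"uller space. In genus 2, $\lambda_1$ takes values near 0 and above $\frac14$, and each $\lambda_j$ has infimum at most $\frac14$; cf.\ \cite{Bu}.)

Let $I(h)=\la\mathcal Eh,h\ra$ be the second variation of $\int(\mathrm{scal}+8)\,d\vol$, normalized to equal $Q$ on TT tensors. The operator $\mathcal E$ annihilates Lie derivatives, and $\dv\mathcal E=0$.

Variations of vector or tensor type are tangent to metrics
$$g_B+e^{2u}\gamma_{\alpha\beta}(dz^\alpha+A^\alpha)(dz^\beta+A^\beta),$$
where $\gamma$ has the area form of $g_S$ and the fibre fields $A_i$ are divergence-free. By Gauss--Bonnet on the fibres, $I$ is a positively weighted integral of $|d_BA|^2$ and $\sum_i|\partial_i\dot\gamma-\mathcal L_{A_i}g_S|^2$. Thus $I\ge0$. A kernel element of tensor type is constant along $B$, hence zero. One of vector type has the form $h=\delta^*\xi$ with $|\xi|\le Ce^u|h|$, in norms taken over the fibres. Since $\dv h=0$, (c) allows an integration by parts, which gives $h=0$.

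Now let $h$ be a kernel element of scalar type, with eigenfunction $f$. Remove its trace-free fibre component by a vector field tangent to $S$. Then remove its mixed component by a field $f\xi$, with $\xi$ a field on $B$. What remains is $fk$, where
$$k=H+\psi e^{2u}g_S=k'-\delta^*\xi$$
and $k'\in H^2$ is invariant. The field $\xi$ is bounded by $Ce^{2u}(|h|+|\nabla h|)$. By (c) and elliptic regularity, $e^{-u}\xi$ and $e^{-u}k$ lie in $L^2$.

The trace-free fibre component of $\mathcal E(fk)=0$ is a multiple of $(\tr H)\Hess_0f$, so $\tr H=0$. For a tensor of the above form whose coefficients vary along $S$, the terms of $I$ containing fibre derivatives $\partial$ are
$$\int e^{-2u}\big(|\partial H|^2-|\partial\tr H|^2-2\,\partial\psi\cdot\partial\tr H\big).$$
The remaining equations therefore give
\begin{equation}\label{rw}
\mathcal Ek'=\mathcal Ek=-\mu e^{-2u}(H-\psi g_B).
\end{equation}
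The right side is divergence-free, so it is orthogonal to $\delta^*\xi$. Hence $I(k')=-\mu\int e^{-2u}|H|^2$.

On the other hand, the variation of scalar curvature along $j=\chi e^{2u}g_S$ is
$$-2\Delta\chi-2\nabla u\cdot\nabla\chi+2e^{-2u}\chi .$$
Since $\Delta u=2-e^{-2u}$, the associated form is $\int2|\nabla\chi|^2+(2+e^{-2u})\chi^2$. So $\chi$ can be chosen such that $k'+j$ does not change the scalar curvature. Then $k'+j$ is an invariant TT tensor plus a Lie derivative, and $I(k'+j)\ge0$ by (a). Also $\la\mathcal Ek',j\ra=0$ by \eqref{rw}, and $I(j)=-2\int|\nabla\chi|^2$. Thus $I(k')\ge0$, and $H=0$.

The divergence of \eqref{rw} now gives $d\psi=0$, so $\psi=0$ by integrability. Hence $h$ is a Lie derivative, and it vanishes as before.
\end{proof}

{\bf \S 2.3.} The Taub--NUT metric with circle length $\e$ is
$$V\,dx^2+V^{-1}\theta^2,\qquad V=1+\frac{\e}{4\pi|x|},\qquad d\theta=*dV,\qquad x\in\R^3 .$$
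For its use in hyperk\"ahler gluing, see \cite{Fo}. Put $r=\max(|x|,\e)$. The functions $x_j$ are harmonic, so $e_j=\Hess x_j$ is a TT solution of $Le_j=0$, of size $O(\e/r^2)$. Let $f_j$ be $e_j$ cut off to $r\le2\e$. For compactly supported $h$ orthogonal to $f_1,f_2,f_3$,
\begin{equation}\label{tn}
Q(h)\ge c\big(\|\nabla h\|^2+\|h/r\|^2\big).
\end{equation}

To see this, note that $\|h/r\|\le C\|\nabla h\|$ by Hardy's inequality, and that $Q$ is a compact perturbation of $\|\nabla h\|^2$. On trace-free tensors, the hyperk\"ahler structure identifies $L$ with three copies of the Hodge Laplacian on anti-self-dual forms. Thus $Q\ge0$, and its null space consists of closed forms. These decay like $1/r$. A parallel form divided by $r$ is not closed to leading order, so they decay one order faster and lie in $L^2$. The space of $L^2$ harmonic forms is one-dimensional \cite{Hi}. Hence the $e_j$ span the null space, and \eqref{tn} follows.

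Let $a,b$ be base indices and $t$ the unit circle direction. For $r\gg\e$, to leading order,
$$(e_j)_{ab}=-\tfrac12(V_a\delta_{jb}+V_b\delta_{ja}-V_j\delta_{ab}),\qquad (e_j)_{tt}=-\tfrac12V_j .$$
Let $\zeta$ be a radial cutoff passing from 0 to 1 on $\rho\le r\le2\rho$, where $\rho/\e\to\infty$. Let $\xi$ be a constant vector on $\R^3$, and let $k$ be a tensor linear in $x$ with $k_{at}=0$. Put $\Theta=\e^2/2$. From $-\Delta V=\e\delta_0$ one gets
\begin{align}
\la e_j,d\zeta\otimes\xi\ra&=\Theta\,\xi_j+o(\e^2),\label{flux1}\\
\la e_j,[\nabla^*\nabla,\zeta]k\ra&=-\Theta\,(2\partial_ak_{aj}-\partial_jk_{aa}+\partial_jk_{tt})+o(\e^2).\label{flux2}
\end{align}
In particular $\la e_i,e_j\ra=\Theta\delta_{ij}$.

\medskip
{\bf \S 2.4.} We now construct the manifold $A$. The idea of closing up a large hyperbolic region by a single knot is due to Purcell--Souto \cite{PS}. We use the circle packing form of it given in \cite{FPS}.

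\begin{proposition}\label{three}
There is $c>0$ such that for each large $R$ there is a sequence of compact orientable hyperbolic $3$-manifolds $A$, with totally geodesic boundary $S\sqcup S'$ of genera $2$ and $3$, and interior simple closed geodesics $\gamma$ of length $\e\to0$, such that:

{\rm (i)} $S\to A\cup_\gamma D^2$ is a homotopy equivalence;

{\rm (ii)} $\partial A$ has an embedded collar of width $R+1$, and has systole at least $c/R$;

{\rm (iii)} $\gamma$ has rotation angle $O(\e^2)$, and every closed geodesic has length at least $\e/C$.

\noindent The constants in {\rm (iii)} may depend on $R$.
\end{proposition}

Besides Thurston's hyperbolization and Dehn filling theorems, the proof uses three results.
\begin{itemize}
\item After an arbitrarily small quasiconformal deformation, the conformal boundary of a convex cocompact hyperbolic 3-manifold has a circle packing with triangular interstices. The circles and interstices can be taken arbitrarily small (\cite{Br}, \cite[\S 2]{FPS}).
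\item Suppose a complete 3-manifold of finite volume is hyperbolic outside a compact subset of its thick part, and $\Ric+2g$ is small enough in $C^1$ and in $L^2$. Then the metric is $C^2$-close to a hyperbolic metric, uniformly in the manifold. This is a special case of \cite[Theorem 2]{HJ1}.
\item Two proper arcs in a ball are homotopic, relative to their endpoints, to disjoint arcs whose exterior is irreducible, boundary irreducible, atoroidal and anannular \cite{My}.
\end{itemize}

\begin{proof}
Take the funnel $S\times[0,\infty)$ on a fixed surface of genus 2. Remove two half-spaces at distance $3R$ from $S$, lying over two fixed points, and identify their faces. This gives a compression body $V$. Its conformal boundary $S'$ is $O(R)$-quasiconformal to a fixed surface, so it has systole at least $c/R$. Let $V'$ be the funnel on $S'$. Then $V\cup V'$ is again a compression body, with fundamental group $\pi_1S*\mathbb Z$.

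Uniformize $S'$ by a Schottky group. After a slight deformation of this group and of $V$ and $V'$, choose a very fine circle packing on $S'$. Remove the half-spaces bounded by the circles and by the dual circles, and double along the faces coming from the circles. The result is the complement of a trivalent graph $\Gamma\subset S'$. It has a rank one cusp along each edge and a totally geodesic thrice-punctured sphere about each vertex.

Two ends with the same conformal boundary differ by $O(e^{-2T})$ at distance $T$, as one sees from their expansions in equidistant surfaces. We may therefore replace the two handlebody cores by those of $V$ and $V'$, with an error $O(e^{-T})$ in $C^1$ and in $L^2$. Here $T\gg R$ is chosen before the packing.

Next we turn $\Gamma$ into a link. Choose an embedded cycle $c_0\subset\Gamma$ running once over the handle of $V$. Adding a circle to an interstice replaces a vertex of $\Gamma$ by a triangle; do this at each vertex not on $c_0$. The cycle $c_0$ and these triangles contain all the vertices, and the remaining edges form a perfect matching.

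A neighborhood of a matching edge is a cylinder $D^2\times I$ with two punctures at each end. Fill it with a pair of arcs as in \cite{My}. Their exterior is hyperbolic, with cusps along the arcs and along $\partial D^2\times I$, and with two totally geodesic thrice-punctured spheres as boundary. So it can be glued in isometrically. Along a spanning tree joining the cycles, let the arcs run from one end of the cylinder to the other. Elsewhere, let each arc return to its own end.

This produces a link in $V\cup V'$. It consists of a knot $K$ homotopic to $c_0$ and one unknotted {\it belt} $\partial D^2\times\{\frac12\}$ in each cylinder. Apply \cite{HJ1} to the double along $S\sqcup S'$. The link complement then has a hyperbolic metric with geodesic boundary, satisfying (ii) with room to spare.

A $1/n$ filling of a belt changes neither the ambient manifold nor the homotopy class of $K$. Fill in this way all belts except one on the spanning tree, with $n$ so large that (ii) persists. The last belt bounds a twice-punctured disc, which is totally geodesic \cite{Ad}. Cut along this disc and insert $j$ copies of the piece with through arcs.

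Each of the two cusp lattices now has a fixed primitive vector and area comparable to $j$. The fixed vectors are the meridian of $K$ and the longitude of the belt. Fill each cusp along a shortest complementary vector, whose length is comparable to $j$. Gluing in the corresponding tube produces an error $O(j^{-2})$ on a set of volume $O(j)$. The tube has core length comparable to $1/j$ and rotation angle $O(j^{-2})$. Apply (P) to the double, with $\kappa=O(j^{-3/2})$ and $v\sim1/j$. It gives a hyperbolic metric within $O(1/j)$ in $C^2$. This defines $A$. With $\gamma$ the core of the filling of $K$, (ii) and (iii) hold.

Finally, $\pi_1(A\cup_\gamma D^2)=(\pi_1S*\mathbb Z)/\la\!\la K\ra\!\ra=\pi_1S$. Relative to $S$, this space has cells of dimensions 1 and 2 only, and their numbers are equal since $\chi(A)=\chi(S)-1$. The relative boundary map over $\mathbb Z[\pi_1S]$ is a surjective square matrix. It is invertible by Kaplansky's theorem, and (i) follows.
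\end{proof}

\section{The Model Metrics.}

Consider metrics
\begin{equation}\label{warp}
g=g_B+e^{2u_1}g_{S_1}+e^{2u_2}g_{S_2},
\end{equation}
where $B$ is a surface and $S_1,S_2$ are closed hyperbolic surfaces. A product of two collars is given on $\R^2$ by the {\it product data}
$$g_B=dx^2+dy^2,\qquad u_1=\log\cosh x,\qquad u_2=\log\cosh y .$$
These descend to the cone $B_1=\R^2/\pm1$ of angle $\pi$, and lift to its triple branched cover $B_3$ of angle $3\pi$.

\begin{theorem}\label{cone}
On each of $B_1$ and $B_3$ there are smooth complete data satisfying \eqref{ein} whose difference from the product data lies in $e^{-\delta(u_1+u_2)}H^m$ near infinity, for some $\delta>0$. On $S_2$-invariant tensors $L\ge c>0$, with $c$ independent of $S_1$.
\end{theorem}

We use the following notation:
\begin{gather*}
s=u_1+u_2,\quad \phi=u_1-u_2,\quad p=\nabla s,\quad v=\nabla\phi,\quad a=|p|^2,\quad b=|v|^2,\\
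E_i=e^{-2u_i},\quad F_i=1-\tfrac12E_i,\quad P=F_1+F_2,\quad G_{ij}=\nabla u_i\cdot\nabla u_j .
\end{gather*}
We write $E$ and $F$ for the corresponding diagonal matrices. Let $\Delta'=\Delta_B+2p\cdot\nabla$, and let $K$ be the curvature of $B$. Then \eqref{ein} reads
\begin{equation}\label{sys}
\Delta'u_i=2F_i,\qquad \Hess s=(1+\tfrac12K)g_B-\tfrac12(ds^2+d\phi^2).
\end{equation}
Taking the trace gives
\begin{equation}\label{K}
K=2P-2-\tfrac12(3a-b).
\end{equation}

We work on $B_1$ and vary the angle at the vertex. Impose the symmetries $(x,y)\mapsto(x,-y)$ and $(x,y)\mapsto(y,x)$, the second of which exchanges $u_1$ and $u_2$. Use polar coordinates $(\varrho,\vartheta)$, with $\vartheta$ of period $2\pi$ and the two axes at $\vartheta=0,\pi$.

For $0<\beta<1$, a {\it $\beta$-solution} is a symmetric solution of \eqref{sys}, smooth off the vertex, with two properties. At infinity it behaves as in Theorem \ref{cone}. Near the vertex it differs from $g_B=d\varrho^2+\beta^2\varrho^2d\vartheta^2$, $u_i=\text{const}$, by $O(\varrho^\nu)$ for some $\nu>0$, together with derivatives in $\log\varrho$ and $\vartheta$. The product data form a $\frac12$-solution. We must reach $\beta=\frac13$ and $\beta=1$.

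We use the standard regularity theory at a conical point, cf.\ \cite{LM}. Applied to the first equation in \eqref{sys}, it gives, after decreasing $\nu$,
\begin{equation}\label{tip}
s=s_0+\tfrac12P(0)\varrho^2+O(\varrho^{2+\nu}),\qquad \phi=c_0\varrho^{1/\beta}\cos\vartheta+O(\varrho^{1/\beta+\nu}).
\end{equation}
Since $\Delta'\phi=2e^{-s}\sinh\phi$, the maximum principle shows that $\phi>0$ on the half of $B_1$ containing the $x$-axis. The later angular modes change sign there, so $c_0>0$.

\begin{lemma}\label{max}
Every $\beta$-solution satisfies $F_i>0$ and $0\le G\le F$. The vertex is the only critical point of $s$, and the level curves of $s$ are strictly convex.
\end{lemma}

\begin{proof}
The maximum principle in \eqref{sys} gives $F_i>0$. Bochner's formula gives
$$\tfrac12\Delta'G_{ij}=\Hess u_i\cdot\Hess u_j+2(G^2)_{ij}-2G_{ij}+(E_i+E_j)G_{ij},$$
while $\frac14\Delta'E_i=E_i(G_{ii}-F_i)$. Let $\lambda$ be the largest eigenvalue of $G+\frac12E$ at a point, and let $w$ be a unit eigenvector, extended as a constant. At that point
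$$\tfrac12\Delta'(G+\tfrac12E)(w,w)\ge2(\lambda-1)G(w,w)+\sum w_i^2E_i(\lambda-1+G_{ii}).$$
This excludes a maximum with $\lambda>1$. At the vertex $\lambda<1$, and at infinity $\limsup\lambda\le1$. Hence $G\le F$. The same inequality shows that $G=F$ holds nowhere.

In particular $a,b\le P$. At a critical point of $s$, the Hessian has eigenvalues $P\pm b/4>0$. As $s$ is proper and has a local minimum at the vertex, it has no other critical point. Let $\phi_1$ and $\phi_2$ be the derivatives of $\phi$ normal and tangent to a level curve. By \eqref{sys} and \eqref{K}, the tangential Hessian of $s$ is
\begin{equation}\label{conv}
s_{22}=\tfrac14\big(3(P-a)+(P-\phi_2^2)+\phi_1^2\big).
\end{equation}
It is non-negative, and could vanish only where $G=F$.
\end{proof}

Call a solution {\it monotone} if $ds\wedge d\phi\ne0$ off the axes.

\begin{lemma}\label{mono}
Monotonicity is preserved along continuous paths of solutions. Monotone solutions with $\frac13\le\beta<1$ satisfy $P\ge c>0$. They have uniformly bounded geometry away from the vertex, and uniformly controlled conical charts at the vertex.
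\end{lemma}

\begin{proof}
The function $q=e^{s/2}*(ds\wedge d\phi)$ is odd across the axes. By \eqref{qeq}, it satisfies a linear homogeneous elliptic equation off the vertex. So a weak sign of $q$ between the axes is a strict sign, and its normal derivative on the axes is then non-zero. The sign is stable near the vertex by \eqref{tip}, and near infinity by the asymptotic condition. Thus monotonicity is both open and closed.

Put $\sigma=s+\log2$. From $F_i>0$ we get $|\phi|\le\sigma$ and $1-e^{-\sigma}\le P\le2\sigma$. Let $l(\sigma)$ be the length of the arc of a level curve between an axis and a diagonal. By \eqref{conv} and $a\le P$,
$$l'=\int\frac{s_{22}}a\ \ge\ \frac14\int\Big(1-\frac{|\phi_2|}{\sqrt P}\Big).$$
Monotonicity gives $\int|\phi_2|\le\sigma$, and $\sigma(1-e^{-\sigma})^{-1/2}\le1+\sigma$. Hence $l'\ge\frac14(l-1-\sigma)$. Since $l$ grows only linearly at infinity, $l\le\sigma+5$ everywhere.

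Suppose $\sigma<\frac15$ at the vertex. On the disc $\{\sigma\le\frac15\}$ we have $K\le-1$, so a curve enclosing the $\varrho$-ball about the vertex has length at least $2\pi\beta\sinh\varrho$. The level $\sigma=\frac15$ therefore comes within bounded distance of the vertex. As $0\le\Delta'\sigma\le4\sigma$, Harnack's inequality bounds $\min\sigma$ from below. This gives $P\ge c$.

The quantities $K$, $\nabla u_i$ and $\Hess s$ are bounded. Elliptic regularity bounds the higher derivatives at scale $\min(\varrho,1)$. The function $s$ is strictly convex on a ball of fixed radius about the vertex, so this ball contains no geodesic loop at the vertex. Geodesic polar coordinates then give the conical charts. Outside this ball, a very small injectivity radius would produce a closed geodesic, by Klingenberg's lemma. The maximum of $s$ on that geodesic would contradict Lemma \ref{max}.
\end{proof}

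In the rest of this section, {\it invariant} means invariant along both fibres. The key estimate is the following, proved in Appendix A.

\begin{lemma}\label{sos}
If \eqref{sys} holds and $0\le G\le F\le1$, then every invariant TT tensor $h\in H^1$ satisfies $Q(h)\ge c\int P|h|^2$, with $c>0$ a universal constant.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{cone}]
Fix a compact interval of angles in $[\frac13,1)$, and a monotone solution with $\beta$ in that interval. On symmetric invariant tensors, the indicial roots of $L$ at the vertex are $\pm n/\beta$ for scalar components and $\pm(n/\beta\pm2)$ for the trace-free part on $B$. Here $n$ is odd for the variation of $\phi$, and even otherwise. So for small $\nu$ the only root in $[-\nu,\nu]$ is 0. It corresponds to rescaling $g_B$ and to shifting $s$. The roots for symmetric vector fields are $\pm(n/\beta\pm1)$ with $n$ even, and these have modulus at least 1.

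Consider the Friedrichs extension of $L$ on these tensors. Its essential spectrum lies in $[2,\infty)$ by \eqref{gap}. An eigentensor is a constant of the kind just described plus $O(\varrho^\nu)$. Its divergence is $O(\varrho^{\nu-1})$, and is then $O(\varrho^{1-\nu})$ by \eqref{comm} and the list of roots. An eigentensor with eigenvalue below 2 is therefore TT. The integrations by parts in Appendix A produce no term at the vertex. Lemmas \ref{mono} and \ref{sos} thus give $L\ge c>0$ uniformly.

Let $\mathcal X$ be the space of symmetric invariant tensors which lie in $e^{-\delta(s-s_0)}H^m$ away from the vertex, for the measure $e^{2(s-s_0)}dA$. Near the vertex, require them to lie in $\varrho^\nu H^m(d\log\varrho\,d\vartheta)$ modulo the two constants. Define $\mathcal Y$ likewise, with $\varrho^{\nu-2}H^{m-2}$ and no constants. The spectral bound, the indicial roots and the bound on $\nabla s$ show that $L:\mathcal X\to\mathcal Y$ has uniformly bounded inverse, for a fixed small $\delta$.

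Changing $\beta$ to $\beta'$ in a conical chart, with a cutoff, produces an error $O(|\beta'-\beta|)$ in $\mathcal Y$. So $\Phi=0$ can be solved on a $\beta'$-interval of uniform length, continuously in $\beta'$. The field $\xi$ in \eqref{gauge} is $O(\varrho^{1-\nu})$, again by the list of roots, and hence vanishes. The new solutions are monotone by Lemma \ref{mono}. Starting from the product data, we reach any $\beta\in[\frac13,1)$ in finitely many steps.

The triple cover of the $\frac13$-solution has angle $2\pi$ at the vertex. There $K$ and $\nabla u_i$ are bounded, so elliptic regularity in conformal coordinates shows that it is smooth. This is the solution on $B_3$.

Next take solutions $g_j$ with $\beta_j\to1$, and subtract from $u_i$ its value at the vertex. A subsequence converges, smoothly off the vertex, to a complete limit. The limit is smooth at the vertex for the reason just given. It solves \eqref{sys} with $E_i=\kappa e^{-2u_i}$ for some $\kappa\ge0$, and it satisfies $0\le G\le F\le1$ and $P\ge c$. Lemma \ref{sos} applies to it.

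Replace $g_j$ by this limit on a fixed ball about the vertex. The error tends to zero. The resulting smooth metric is close to the limit on larger and larger balls, and equals $g_j$ outside the fixed ball. By \eqref{ims} it has a uniform spectral bound. The same perturbation, now without a cone point, gives the solution on $B_1$.

Finally, apply Lemma \ref{fibre} with $S=S_1$, in the class of $S_2$-invariant tensors. Lemma \ref{sos} and \eqref{comm} give (a). By \eqref{gap}, $L\ge2-o(1)$ near infinity, which gives (b). Since $|\nabla u_1|^2\le1<2$, Agmon's weighted estimate gives (c).
\end{proof}

\section{Proof of Theorem \ref{main}.}

In Steps I--III all metrics have the form $g_X+e^{2u}g_\Sigma$, with $\dim X=4$, and all tensors are $\Sigma$-invariant. The area of $\Sigma$ is divided out of all integrals, so nothing depends on $\Sigma$. We choose $R$ large and then $\e$ small. Constants $c,C$ are independent of both, while the symbols $O$ and $\lesssim$ may involve $R$.

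\medskip
{\bf Step I. The Approximate Wall.}

Let $A$ be given by Proposition \ref{three}, and let $Y$ be its double. Slit $Y\times\R$ along $S\times[0,\infty)$. Take a further copy of $A\times\R$, and attach the two halves $y\ge0$ and $y\le0$ of $S\times\R$ to the two lips of the slit, by $y\mapsto|y|$. Fold the other boundary component $S'\times\R$ onto itself by $y\mapsto-y$.

Give the resulting 4-manifold $X_0$ the metric $g_{\rm hyp}+dy^2$, and set $u=\log\cosh y$. It has two ends. One has cross-section $Y$. The other has cross-section $Y_0^+$, obtained by inserting two copies of $A$ into $Y$ along $S$.

The space $X_0\times\Sigma$ is locally $\HH^3\times\HH^3$, except along $S\times\{0\}$ and $S'\times\{0\}$. Within distance $R$ of these, it is given by the product data on $B_3$ and on $B_1$ respectively. Insert the metrics of Theorem \ref{cone}, cutting off between radii $R/2$ and $R$. The error is at most $Ce^{-cR}$ in $H^{m-2}$.

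Now consider $\gamma\times\R$ in the extra copy of $A\times\R$, and let $\varrho$ be the distance to $\gamma$. By Proposition \ref{three}(iii), on $\varrho\le2$ the metric is within $O(\e)$ of
\begin{equation}\label{bg}
\hat g+\ell^2dt^2,\qquad \ell=\cosh\varrho,\qquad t\in\R/\e\mathbb Z,
\end{equation}
where $\hat g$ is the metric of $\HH^2\times\R$. Let $z\in\HH^2\times\R$ be a point with $|z|\le\e^{0.78}$, and let $x$ be normal coordinates at $z$. Let $r$ equal $|x|$, truncated to lie between $\e$ and 1, and set $r=1$ on the rest of the manifold.

Over the complement of $z$, replace the trivial circle bundle by a bundle of degree one about $z$. Choose a connection $\theta$, of period $\e$, which is the Dirac monopole near $z$. Require it to be trivial where $\varrho\ge1$ or $y\le-1$, and independent of $y$ for $y\ge1$. Near $z$ use the metric
$$V\hat g+V^{-1}\ell^2\theta^2,\qquad V=1+\frac{\e\,\ell(z)}{4\pi|x|}.$$
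Interpolate to the exact Taub--NUT metric, with $u$ constant, on $|x|\le\e$. At unit distance from $z$ all changes are locally $O(\e)$, and we cut them off there, keeping only the twisting by $\theta$ for $y\ge1$. The error in \eqref{ein} is $O(\e/r^2)$.

Call the new manifold $X$. On its second end the cross-section is a manifold $Y^+$, obtained from $Y_0^+$ by a Dehn surgery on one copy of $\gamma$. The metric on $Y^+$ has an error $O(\e)$ on a set of volume $O(\e)$. By (P), with $v\gtrsim\e$, it is within $O(\e^{3/2})$ of a hyperbolic metric in $H^m$. Interpolate to this hyperbolic metric on $2R\le|y|\le2R+1$. This completes the definition of $\tilde g=\tilde g_z$.

The manifold $X_0$ retracts to $Y\cup_SA$. At the fixed point of the circle action, $y$ has a critical point of index 2, whose descending disc is attached along $\gamma$. Hence $X\simeq Y\cup_S(A\cup_\gamma D^2)$. With Proposition \ref{three}(i), this gives
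\begin{equation}\label{top}
Y\to X\ \text{is a homotopy equivalence},\qquad \pi_1Y^+\to\pi_1X\ \text{is onto}.
\end{equation}
For the second statement, note that $\pi_1X$ is generated by loops in $Y\setminus S$ and one loop crossing $S$. All of these come from $Y^+$.

\medskip
{\bf Step II. The Linear Estimate.}

We define a weight $\omega$, depending on a large absolute constant $\Lambda$. On each interior Margulis tube of each copy of $A$, of radius $\varrho_0$ and with radial coordinate $\varrho$, set
$$\log\omega=1.41\,\big(\varrho_0-\Lambda-\max(\varrho,\Lambda)\big)_+ .$$
These tubes miss the collars of width $R$. Elsewhere set $\omega=1$. On $r\le1/\Lambda$, multiply $\omega$ by $(\Lambda\max(r,\Lambda\e))^{-0.49}$.

The tube about $\gamma$ has radius $|\log\e|+O(1)$, and no tube has radius greater than $|\log\e|+O(1)$. Thus $\omega\lesssim\e^{-1.41}r^{-0.49}$ everywhere, and the two sides are comparable near $z$. Put $\|h\|_E^2=\|\nabla h\|^2+\|h/r\|^2$.

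\begin{lemma}\label{lin}
If $\la h,f_j\ra=0$ for $j=1,2,3$, then $Q(h)-\big\||\nabla\log\omega|h\big\|^2\ge c\|h\|_E^2$.
\end{lemma}

\begin{proof}
We check the inequality for tensors supported in each of five kinds of region. Where the curvature is bounded, $Q(h)\ge\|\nabla h\|^2-C\|h\|^2$, so a strict spectral bound also controls $\|\nabla h\|$. Hardy's inequality then controls $\|h/r\|$.
\begin{itemize}
\item Within distance $R/2$ of the cones, $\omega=1$ and Theorem \ref{cone} applies.
\item Away from the cones and the deep parts of the tubes, $\omega=1$ and the first bound in \eqref{gap} applies.
\item In a tube times $\R$, with $r\ge1/\Lambda$, the second bound in \eqref{gap} applies, and $1.41^2<2$.
\item On $\sqrt\Lambda\,\e\le r\le1/\sqrt\Lambda$, the curvature is a small multiple of $r^{-2}$. Hardy's inequality on $\R^3$ has constant $\frac14>0.49^2$.
\item On $r\le\Lambda\e$, $\omega$ is constant and \eqref{tn} applies. To leading order the $\Sigma$-component contributes its Dirichlet integral.
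\end{itemize}
In each region $\tilde g$ is as close to the model as we wish, in scale invariant $C^2$ norm. Now use \eqref{ims}. Take slowly varying cutoffs between the first three regions, and logarithmic cutoffs in $r$ between the last three. The loss is an arbitrarily small multiple of $\|h/r\|^2$.
\end{proof}

Define
$$\|h\|_{\mathcal X}=\sum_{i\le m}\|\omega r^{i-1}\nabla^ih\|,\qquad \|f\|_{\mathcal Y}=\sum_{i\le m-2}\|\omega r^{i+1}\nabla^if\| .$$
By Lax--Milgram, the problem $Lh=f+\sum\lambda_jf_j$, $\la h,f_j\ra=0$, has a unique solution. The weight is constant on the support of the $f_j$, so Lemma \ref{lin} applies to $\omega h$. Together with local elliptic estimates it gives $\|h\|_{\mathcal X}\le C\|f\|_{\mathcal Y}$.

A unit ball at depth $d$ in a tube has volume at least $ce^{-2d}$. Outside the interior tubes, its volume is at least $c/R$. Near $z$, a ball of radius $r$ has volume comparable to $\e r^3$. Hence, for $i\le2$,
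\begin{equation}\label{sup}
r^i|\nabla^ih|\le C\sqrt R\,\|h\|_{\mathcal X}\ \text{ everywhere},\qquad r^i|\nabla^ih|\lesssim\eta\,\|h\|_{\mathcal X}\ \text{ on } |x|\le1,
\end{equation}
where $\eta=\e^{0.9}$. The second bound comes from $r\,\omega^{-1}(\e r^3)^{-1/2}\lesssim\e^{0.91}r^{-0.01}$.

\medskip
{\bf Step III. The Nonlinear Problem.}

Apart from the error at the cones, each error in Step I has $\mathcal Y$-norm $O(\e^{3/2-1.41})$. So $\|\Phi(\tilde g)\|_{\mathcal Y}\le Ce^{-cR}+O(\e^{0.09})$. By \eqref{sup} and its higher order analogues, the nonlinear terms have norm at most $C\sqrt R\,\|h\|^2_{\mathcal X}$, with the corresponding Lipschitz bound.

Fix $R$ large. For small $\e$, the contraction principle gives $g=\tilde g+h$, continuous in $z$, with
$$\Phi(g)=\sum\lambda_jf_j,\qquad \|h\|_{\mathcal X}\le Ce^{-cR}.$$

We now choose $z$ so that $\lambda=0$. Cut off $e_j$ at a fixed small radius, and pair the equation with it. For the metric $\tilde g$ one has $Le_j=O(\e/r^3)$. By \eqref{sup}, the terms linear in $h$ contribute $O(\e^2\eta|\log\e|)$, and the nonlinear terms contribute $O(\e\eta^2)$. Both are $O(\e^{2.8})$.

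It remains to compute $\la\Phi(\tilde g),e_j\ra$. Put $\mathbf a=\nabla u(z)$ and $\mathbf b=\nabla\log\ell(z)$. The components of $\Phi(\tilde g)$ along $X$ are
$$D\Ric(k)-2\Hess(\mathbf a\cdot x)+O(\e/r),\qquad k=2(\mathbf b\cdot x)V^{-1}\ell(z)^2\theta^2 ,$$
computed on Taub--NUT space. The interpolation at $r\sim\e$ changes $k$ and $\mathbf a\cdot x$ by compactly supported terms, which do not affect the pairing with $e_j$. The remainder contributes $O(\e^3|\log\e|)$, and the Hessian contributes $-2\Theta\mathbf a_j$.

Since $e_j$ is a TT element of the kernel, the contribution of $k$ is the limit of $\la[D\Ric,\zeta]k,e_j\ra$. We have $D\Ric=\frac12L+\delta^*(\dv-\frac12d\tr)$, and $\dv k-\frac12d\tr k\to-\mathbf b$ at infinity. So \eqref{flux2} and \eqref{flux1} each give $-\Theta\mathbf b_j$. Altogether,
$$\la\Phi(g),e_j\ra=-\Theta\,\partial_j(2\log\ell+2u)(z)+O(\e^{2.8})=-\e^2z_j+O(\e^{2.8}).$$

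On the sphere $|z|=\e^{0.78}$ the first term dominates. By Brouwer's theorem, all three pairings vanish for some $z$ inside the sphere. For this $z$, $\Phi(g)=0$. The tensor $r^2(\Ric_g+2g)$ is uniformly small, so Hardy's inequality absorbs the right side of \eqref{gauge}. Thus $g$ is Einstein.

\medskip
{\bf Step IV. Stability of the Wall.}

\begin{proposition}\label{wall}
For small $\e$ and every $\Sigma$, the metric $g$ on $X\times\Sigma$ has $L\ge c'$ for some $c'>0$.
\end{proposition}

\begin{proof}
We first treat invariant tensors. The essential spectrum lies in $[1,\infty)$ by \eqref{gap}. Suppose $Lh=\lambda h$ with $\lambda\le0$ and $h\ne0$. Then $h$ is TT. Write $h=e+h'$, with $e=\sum c_je_j$ and $\la h',f_j\ra=0$. Lemma \ref{lin} remains true for $g$, so $\mathbf c=(c_j)\ne0$. Normalize $|\mathbf c|=1$.

By \eqref{sup}, $\|rLe\|\lesssim\eta$. Also $\|e\|_E\lesssim1$ and $\|e\|\lesssim\e$, while pairing with the $f_j$ shows that $\|h\|\gtrsim\e$. From
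$$\lambda\|h\|^2=Q(e)+2\la Le,h'\ra+Q(h')$$
we get $|\lambda|\e^2\lesssim\eta$. Pairing the equation with $h'$ gives $\|h'\|_E^2+|\lambda|\|h'\|^2\lesssim\eta^2+|\lambda|\e^2$. Therefore
\begin{equation}\label{small}
\|h\|\lesssim\eta,\qquad \|h'\|_E\lesssim\eta^{1/2}.
\end{equation}

Let $\zeta$ be the cutoff of \S 2.3, with $\rho=\e^{3/4}$. A subscript 0 refers to the Einstein metric given by \eqref{bg} and $u=\log\cosh y$. Let $\xi$ be a fixed vector field on $\HH^2\times\R$, supported near the origin. Put $k=\delta_0^*\xi$ and $\xi'=(\nabla^*\nabla+2)_0\,\xi$, so that $L_0k=\delta_0^*\xi'$. Assume that $k(0)=0$. We transplant these circle invariant tensors to $X$ using $\theta$.

On $r\ge\rho$, the connections of $g$ and of the background differ by $O(\e/r^2+\eta/r)$, and $|k|\lesssim r$. Hence
\begin{align*}
\delta^*(\zeta\xi)&=\zeta\,\delta_0^*\xi+\operatorname{sym}(d\zeta\otimes\xi)+O(\e/r^2+\eta/r),\\
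L(\zeta k)&=\zeta\,\delta_0^*\xi'+[L_0,\zeta]k+O(\e/r^2+\eta/r).
\end{align*}
The first formula also holds for $\xi'$.

Pair these formulas with $h$. By \eqref{small}, the remainders contribute
$$O(\eta\,\e^{3/2}\rho^{-1/2}+\eta^2\e^{1/2})=o(\e^2).$$
The terms containing derivatives of $\zeta$ are $O(1/\rho)$, on a set of volume $O(\e\rho^3)$. Their pairing with $h'$ is $O((\eta\e\rho^3)^{1/2})=o(\e^2)$. Their pairing with $e$ is given by \eqref{flux1} and \eqref{flux2}, since $|k(z)|\lesssim|z|=o(\rho)$.

If $k$ has no base component near the origin, then $\dv h=0$ and $Lh=\lambda h$ yield
\begin{equation}\label{eig}
\lambda\,\big(\mathbf c\cdot\xi(0)+o(1)\big)=\mathbf c\cdot\xi'(0)+\mathbf c\cdot\nabla k_{tt}(0)+o(1).
\end{equation}
Near the origin, take $\xi$ to be a Killing field of $\HH^2\times\R$ with $\xi(0)=\mathbf c$. Then $k$ has only fibre components, $k(0)=0$, and $k_{tt}=\xi\cdot\nabla\log\ell$. The identity $\xi'=-2\dv k+\nabla\dv\xi$ gives $\xi'(0)=\Hess(\log\ell+2u)\,\mathbf c$. Since $\Hess(2\log\ell+2u)=2\hat g$ at the origin, \eqref{eig} reads $\lambda(1+o(1))=2+o(1)$. This contradicts $\lambda\le0$.

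Now fix $\e$. We have proved hypothesis (a) of Lemma \ref{fibre}, and (b) follows from \eqref{gap}. It remains to verify (c).

On each end, $g$ differs from a product by a tensor in $H^m$, hence by $o(e^{-y})$, where $y\to+\infty$ along the end. Let $h$ be an $L^2$ kernel element belonging to a single mode of scalar or vector type. Agmon's estimate gives $e^{(1-\delta)y}h\in L^2$ for all $\delta>0$.

Let $h_0$ be the part of $h$ pulled back from the collar $\R\times\Sigma$. On the orthogonal complement of such tensors, the product operator is bounded below by a constant greater than 1. So $e^{(1+\delta)y}(h-h_0)\in L^2$ for small $\delta$. The tensor $h_0$ solves a system of ordinary differential equations, up to a term $O(e^{-(3-\delta)y})$. The decaying characteristic exponents of the system are 2 for the trace-free part along $\Sigma$, 3 for the mixed part, and $1+\sqrt5$ for the rest. Thus
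$$h=e^{-2y}T+O(e^{-(2+\delta)y}),$$
in orthonormal frames, where $T$ is a trace-free tensor on $\Sigma$.

Average the mixed component of the linearized Einstein equation over the compact factor. This is the Codazzi equation, and its term of order $e^{-3y}$ gives $\dv_\Sigma T=0$. So $T$ is of tensor type, and hence $T=0$. This proves (c).
\end{proof}

\medskip
{\bf Step V. The Closed Manifolds.}

Let $\Sigma\subset Z_0$ be the given surface. The subgroup $\pi_1\Sigma$ is separable \cite{Lo}. So for any $T$ there is a finite cover to which $\Sigma$ lifts isometrically, with an embedded collar of width $T$. The lift is still non-separating. Cut along it to obtain a manifold $U$, and let $Z$ be the cyclic cover made of $2k$ copies of $U$.

For $1\le i\le k$, choose $i$ disjoint copies of $U$ in $Z$. Over each of them replace $Y\times U$ by $Y^+\times U$. Along each boundary component insert the wall $X\times\Sigma$, cut off to the product metrics near $|y|=T$. Call the result $M_i$.

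As $T\to\infty$, the error in \eqref{ein} tends to zero in $H^{m-2}$. The geometry of $M_i$ is bounded uniformly in $T$. By Proposition \ref{wall}, \eqref{gap} and \eqref{ims}, $L$ has a uniform positive lower bound. So for large $T$, (P) gives a strictly stable Einstein metric $g_i$ on $M_i$.

Outside sets of bounded volume, $g_i$ differs from the product metrics by a tensor of bounded $L^2$ norm. Hence
$$\vol(g_i)=\vol(Y)\vol(Z)+i\,\big(\vol Y^+-\vol Y\big)\vol U+O\big(\sqrt{\vol U}\big).$$
Here $\vol U\to\infty$, and $\vol Y^+$ is close to $2\vol Y$. This proves the volume inequalities.

It remains to identify $M_i$. Regard $X$ as a compact cobordism from $Y$ to $Y^+$. Form $W$ from $Y\times Z\times[0,1]$ by attaching $X\times U$ along $Y\times U\times\{1\}$, for each chosen copy of $U$. Then $W$ is a cobordism from $Y\times Z$ to $M_i$, and $Y\times Z\to W$ is a homotopy equivalence by \eqref{top}.

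Up to homotopy, $W$ is obtained from $M_i$ by attaching the pairs $(X,Y^+)\times(U,\partial U)$. By \eqref{top}, the first factor has cells of dimension at least 2. The second has cells of dimension at least 1. So $\pi_1M_i\to\pi_1W$ is an isomorphism, and Poincar\'e duality shows that $W$ is an $h$-cobordism.

The fundamental group of a closed non-positively curved manifold has trivial Whitehead group \cite{FJ}. By the $s$-cobordism theorem, $M_i$ is diffeomorphic to $Y\times Z$. This completes the proof of Theorem \ref{main}. \qed

\section{Further Remarks.}

{\bf \S 5.1.} A strictly stable Einstein metric attracts all nearby metrics under the normalized Ricci flow, up to scale and diffeomorphism, cf.\ \cite{Ye}. So on $Y\times Z$ there is an open set of initial metrics for which the flow exists for all time and converges, but does not find the locally symmetric structure.

\medskip
{\bf \S 5.2.} The proof uses the product structure, and the flexibility of knots in one factor, in an essential way. It does not decide whether an irreducible locally symmetric space, such as a real hyperbolic manifold of dimension at least 5, can carry a second Einstein metric. Also, $Z$ depends on $k$, so we do not obtain infinitely many Einstein metrics on one product.

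\appendix
\section{}

We keep the notation of \S 3, and put $P'=F_1-F_2$ and $c=p\cdot v$. Write $\dv'=\dv+2p\,\cdot$ for the divergence with respect to $e^{2s}dA$. The sign $\equiv$ means equality up to such a divergence. Note that $\Delta_Bs=2(P-a)$ and $\Delta_B\phi=2(P'-c)$.

\begin{proof}[Proof of Lemma \ref{sos}]
Let $h=H+\sum w_ie^{2u_i}g_{S_i}$. Then
$$|\nabla h|^2=|\nabla H|^2+2\sum|\nabla w_i|^2+4\sum|(H-w_i)\nabla u_i|^2 .$$
In an eigenframe of $h$, with sectional curvatures $K_{\alpha\beta}$,
$$-2\mathring R(h)\cdot h=4|h|^2+2\sum_{\alpha<\beta}K_{\alpha\beta}(h_\alpha-h_\beta)^2 .$$
Write $H=N+\tau g_B$, with $N$ trace-free. The integrand of $Q$ is therefore
\begin{align*}
\mathcal Q={}&|\nabla H|^2+2\sum|\nabla w_i|^2+4|h|^2+4K|N|^2\\
&-4\sum\Hess u_i\cdot(H-w_i)^2-8G_{12}(w_1-w_2)^2 .
\end{align*}

Since $\tr h=0$, we may write $w_{1,2}=-\frac12\tau\pm\chi$. Then $|h|^2=|N|^2+3\tau^2+4\chi^2$. Put
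$$W=\dv'N,\qquad X=\nabla\tau+3\tau p,\qquad \Xi=\nabla\chi+\chi p-Nv .$$
The condition $\dv h=0$ reads $W=-X+2\chi v$. On a surface,
$$|\nabla N|^2\equiv|W-2Np|^2+|W|^2+(\Delta_Bs-2K)|N|^2 .$$
Use this, substitute \eqref{sys} and \eqref{K}, and integrate the term $8\chi N\cdot\Hess\phi$ by parts. The result is
\begin{align*}
\mathcal Q\equiv{}&2|W-Np|^2+(2P+b)|N|^2+3|\nabla\tau|^2+(12-18P+18a)\tau^2\\
&+4|\nabla\chi|^2+(16-8P+8b)\chi^2-8N(\nabla\chi,v)-8\chi W\cdot v\\
&+6\tau\big(N(p,p)+N(v,v)\big)+24(P'-c)\tau\chi .
\end{align*}
With the divergence condition and $\Delta's=2P$, this becomes
\begin{align}
\mathcal Q\equiv{}&2|X+Np|^2+3|X|^2+4|\Xi|^2+(2P-b)|N|^2+(12-9a)\tau^2+(16-4a)\chi^2\notag\\
&+6\tau\big(N(p,p)+N(v,v)\big)+24(P'-c)\tau\chi .\label{q1}
\end{align}

We have the four divergences
\begin{align*}
n_1&=\tfrac12\dv'(\tau^2p)=\tau X\cdot p+(P-3a)\tau^2,\\
n_2&=\dv'(\tau Np)=N(p,X)-\tau X\cdot p+2c\tau\chi-\tfrac72\tau N(p,p)-\tfrac12\tau N(v,v),\\
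n_3&=\dv'(\tau\chi v)=\tau\,\Xi\cdot v+\chi X\cdot v+\tau N(v,v)+(2P'-4c)\tau\chi,\\
n_4&=\tfrac12\dv'(\chi^2p)=\chi\,\Xi\cdot p+\chi N(p,v)+(P-a)\chi^2 .
\end{align*}
Add $4(n_2-n_1-n_3-n_4)$ to \eqref{q1}. With $t=2-P$ and $d=2P-a-b$, completing squares gives
\begin{align}
\mathcal Q\equiv{}&|X|^2+|2X+2Np-2\tau p-\chi v|^2+|2\Xi-\chi p-\tau v|^2+d|N|^2\notag\\
&+(6t+d)\tau^2+(16P'-6c)\tau\chi+(4+6t+d)\chi^2 .\label{q2}
\end{align}

Let $d_i=F_i-G_{ii}\in[0,1]$. Then $d=2(d_1+d_2)$, and $\mu=|P'-c|=|d_1-d_2|$ is at most $\min(1,d/2)$. Also $|P'|\le t$. Hence
$$|(16P'-6c)\tau\chi|\le(10t+6\mu)|\tau\chi|\le5t(\tau^2+\chi^2)+\mu\big(\tfrac95\tau^2+5\chi^2\big).$$
So the second line of \eqref{q2} is at least $(t+d/10)\tau^2+\chi^2$.

Since $b\le P$, we have $a\ge P-d$, and so $3a-P\ge4-2t-3d$. The identity $\int n_1=0$ now gives
$$4\int\tau^2\le\int(2t+3d)\tau^2+\sqrt2\,\|\tau\|\,\|X\| .$$
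Thus $Q$ controls $\|\tau\|^2$, as well as $\|X\|^2$ and $\|\chi\|^2$. The second square in \eqref{q2} then controls $\int a|N|^2=2\|Np\|^2$. As $a+d\ge P$, the lemma follows. The computation applies equally when $E_i=\kappa e^{-2u_i}$ with $\kappa\ge0$.
\end{proof}

Finally we derive the equation used in Lemma \ref{mono}. Let $J$ be rotation by $\pi/2$, and put $\xi=e^{s/2}Jp$, so that $q=\xi\cdot v$. Then $\dv'\xi=0$ and $\xi(s)=0$. By \eqref{sys}, $(\mathcal L_\xi g_B)v=-\frac12e^{s/2}b\,Jv$. Differentiating $\Delta'\phi=2e^{-s}\sinh\phi$ along $\xi$ gives
$$\Delta'q=\big(E_1+E_2+\tfrac54b\big)q-e^{s/2}\Hess\phi(v,Jv).$$
In the frame $p/|p|$, $Jp/|p|$, the Hessian of $\phi$ is determined by $\nabla q$ and $\Delta_B\phi$. Substituting it yields
\begin{equation}\label{qeq}
\Delta'q+\frac{(\phi_1^2-\phi_2^2)q_1+2\phi_1\phi_2q_2}{|p|}=\Big(E_1+E_2+\frac54b-\frac{(1+\frac12K)b-c\,\Delta_B\phi}{a}\Big)q .
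\end{equation}
The coefficients are smooth wherever $p\neq0$.

\end{document}
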